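# Well-posedness of instantaneously complete Yamabe flows

Claude

*Autonomous unpublished manuscript*

We prove that every conformal metric on hyperbolic space of dimension $m\ge3$ is the initial metric of exactly one instantaneously complete Yamabe flow, as conjectured by Schulz. On general manifolds, we characterise the conformal classes in which such flows always exist. We prove their uniqueness under a volume growth condition whose constant is optimal for $m\geq4$.

Throughout, $M$ is a connected, noncompact manifold of dimension $m\ge3$ without boundary, and all metrics are smooth. A *Yamabe flow* with initial metric $g_0$ is a family $(g(t))_{t\in[0,T[}$, smooth up to $t=0$, which satisfies
$$\tfrac{\partial}{\partial t}g(t)=-\mathrm R_{g(t)}\,g(t),\qquad g(0)=g_0, \tag{1}$$
where $\mathrm R$ denotes scalar curvature. It is *instantaneously complete* if $g(t)$ is complete for all $t>0$.

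On surfaces, Giesen and Topping [4, 17] proved that every initial metric has exactly one instantaneously complete flow. On hyperbolic space $(\mathbb H,g_{\mathbb H})$ of dimension $m\ge3$, Schulz [15] proved existence for every conformal initial metric. He had conjectured uniqueness in [14], and proved it there when $g_0$ is bounded by a multiple of the Euclidean metric of the Poincaré ball and the flows are either rotationally symmetric or assumed to satisfy $g(t)\ge m(m-1)t\,g_{\mathbb H}$. We prove the conjecture in full.

**Theorem 1** (well-posedness). *Let $g_0$ be any conformal metric on $(\mathbb H,g_{\mathbb H})$, $m\geq 3$. There is a Yamabe flow $(g(t))_{t\in[0,\infty[}$ with $g(0)=g_0$ and $g(t)\ge m(m-1)t\,g_{\mathbb H}$ such that:*

(1) *every instantaneously complete Yamabe flow starting from $g_0$ is a restriction of it;*

(2) *if $g_0$ is complete, then every Yamabe flow starting from $g_0$ is a restriction of it.*

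*Remark.* Existence is [15, Theorem 1]. Statement (2) extends the rigidity result [15, Theorem 2] from $g_0=g_{\mathbb H}$ to all complete conformal metrics.

Theorem 1 is a special case of the next two results. Following the terminology used on surfaces, we call a flow $(g(t))_{t\in[0,T[}$ *maximally stretched* if every Yamabe flow $(\tilde g(t))_{t\in[0,\tilde T[}$ in the same conformal class with $\tilde g(0)\le g(0)$ satisfies $\tilde T\le T$ and $\tilde g(t)\le g(t)$. Such a flow is determined by its initial metric.

**Theorem 2** (existence). *Every metric $g_0$ on $M$ is the initial metric of a maximally stretched Yamabe flow $(g(t))_{t\in[0,T[}$ with $0<T\le\infty$. Moreover:*

(1) *If $\hat g$ is conformal to $g_0$ and $\mathrm R_{\hat g}\le-1$, then $T=\infty$ and $g(t)\ge t\hat g$.*

(2) *Every metric in a given conformal class admits an instantaneously complete Yamabe flow if and only if the class contains a complete metric $\hat g$ with $\mathrm R_{\hat g}\le-1$ outside a compact set. In that case the maximally stretched flows are instantaneously complete.*

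*Remark.* In [16] it is observed that the method of [15] applies to complete backgrounds of constant negative scalar curvature. Existence of any flow on a general noncompact manifold is described there as unknown.

For a complete metric $\hat g$ with metric balls $B_r$ around a fixed point, let
$$\beta(\hat g):=\limsup_{r\to\infty}\ r^{-2}\log\operatorname{Vol}_{\hat g}(B_r).$$

**Theorem 3** (uniqueness). *Let $(M,\hat g)$ be complete with $\mathrm R_{\hat g}\le-1$ outside a compact set. A Yamabe flow in the conformal class of $\hat g$ is a restriction of the maximally stretched flow with the same initial metric in each of the following cases.*

(1) *The flow is instantaneously complete, and $\beta(\hat g)<\frac1{4(m-1)}$ if $m\ge4$, or $\beta(\hat g)<\frac1{16}$ if $m=3$.*

(2) *The initial metric is complete, and $\beta(\hat g)<\frac{m-2}{4(m-1)(m+2)}$.*

*Remark.* If the Ricci curvature of $\hat g$ is bounded below, then $\beta(\hat g)=0$. Another example is the complement of a closed submanifold of dimension $n>\frac{m-2}2$ in a closed manifold $(X,g_X)$. If $r$ is the distance to the submanifold, then $r^{-2}g_X$ has exponential volume growth and scalar curvature $(m-1)(m-2-2n)+O(r)$ as $r\to0$, see [16, §2.2]. Theorem 3 therefore also settles the uniqueness question left open after [16, Theorem 2].

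In contrast with dimension two, some growth condition is necessary.

**Theorem 4** (non-uniqueness). *For every $m\ge3$ there is a complete manifold $(M,\hat g)$ with $\mathrm R_{\hat g}\le-1$ outside a compact set and $\beta(\hat g)<\infty$, on which two different complete Yamabe flows start from the same complete conformal metric. For $m\ge4$, the value $\beta(\hat g)$ can be chosen arbitrarily close to $\frac1{4(m-1)}$.*

Thus the constant in Theorem 3 (1) is optimal for $m\ge4$. We do not claim optimality of the constant $\frac1{16}$ or of the constant in Theorem 3 (2).

The closest results for the fast diffusion equation on manifolds are due to Grillo, Ishige and Muratori [5], who relate uniqueness to stochastic completeness, and to Grillo, Muratori and Punzo [6]. As in [6], we integrate in time to reduce uniqueness to an elliptic inequality. The time weights come from the scaling used by Bénilan and Crandall [2]. The main new step, in Lemmata 3 and 4, converts completeness into a lower bound for the flow without any curvature estimate.

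## Proofs of the main results

Fix a background metric $\hat g$ in the conformal class. Derivatives and integrals refer to $\hat g$. If $\hat g$ is complete, $\rho$ denotes the distance from a fixed point. Set
$$\eta=\frac{m-2}4,\qquad p=1+\frac1\eta,\qquad \kappa=\frac{\eta}{m-1},\qquad L=\frac1\kappa\Delta-\mathrm R_{\hat g}.$$
The metric $U^{1/\eta}\hat g$ has scalar curvature $-U^{-p}LU$. Hence (1) becomes
$$\partial_tU^p=(\eta+1)LU,\qquad\text{equivalently}\qquad U^{p-1}\partial_tU=\eta LU, \tag{2}$$
for a positive function $U$ with initial value $U_0$. A function $(a+ct)^\eta\varphi(x)$ is a subsolution of (2) if $L\varphi\ge c\varphi^p$, and a supersolution if $L\varphi\le c\varphi^p$.

We use the comparison principle on relatively compact domains: a subsolution $\underline U\geq0$ stays below a supersolution $\overline U>0$ if it does so on the parabolic boundary. In all our applications, one of the two has bounded time derivative on $\{\underline U>\overline U\}$. The principle then follows by subtracting the two inequalities at a positive maximum of $e^{-\lambda t}(\underline U-\overline U)$, with $\lambda$ large.

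The first part of the following lemma adapts [15, Lemmata 4, 5 and 7].

**Lemma 1** (barriers). *Let $B$ be a geodesic ball whose radius $r_0$ is less than the injectivity radius at its centre. Let $\psi=r_0^2-r^2$, where $r$ is the distance from the centre.*

(i) *There is $C>0$ such that every positive solution of (2) on $\overline B\times[0,T]$ satisfies*
$$(a-Ct)_+^\eta\,\psi^2\le U\le(A+Ct)^\eta\,\psi^{-2\eta}.$$
*Here $a>0$ depends on $U$ only through a positive lower bound for $U_0|_B$, and $A$ only through an upper bound.*

(ii) *For every smooth, connected, relatively compact domain $\Omega\supset\overline B$ there is a function $\varphi_\Omega$ with $\varphi_\Omega=1$ on $\partial B$ and $\varphi_\Omega=0$ on $\partial\Omega$, such that $0<\varphi_\Omega\le1$ and $L\varphi_\Omega\ge\varphi_\Omega^p$ in $\Omega\setminus\overline B$.*

*Proof.* (i) Since $\Delta\psi^2=2|\nabla\psi|^2+2\psi\Delta\psi$, we have $L\psi^2>0$ near $\partial B$. Hence $L\psi^2\ge-C\psi^{2p}$ in $B$. Moreover, $L\psi^{-2\eta}\le C\psi^{-2\eta-2}=C\psi^{-2\eta p}$. The comparison principle gives the claim.

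(ii) Solve $\Delta\varphi_\Omega=\Lambda\varphi_\Omega$ with the stated boundary values, where $\Lambda>0$ satisfies $\Lambda/\kappa-\mathrm R_{\hat g}\ge1$ in $\Omega$. By the strong maximum principle $0<\varphi_\Omega\le1$, so $L\varphi_\Omega\ge\varphi_\Omega\ge\varphi_\Omega^p$. □

Differential inequalities for locally Lipschitz functions are understood weakly, with nonnegative, compactly supported Lipschitz test functions $\Psi$. If an inequality holds on an open set, any such $\Psi$ vanishing outside that set is admissible, as one sees by approximating it with $(\Psi-\varepsilon)_+$.

**Lemma 2** (envelopes). *Let $O\subset M$ be open and let $Q$ be smooth on $O\times{]\tau,T]}$, with $Q(\cdot,s)\to\infty$ locally uniformly as $s\searrow\tau$. Then $P=\min_sQ(\cdot,s)$ is locally Lipschitz, and $\partial_sQ(x,s)\le0$ whenever $Q(x,s)=P(x)$. If $H$ is continuous and $LQ(x,s)\le H(x)$ at all these points, then $LP\le H$ in $O$.*

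*Proof.* The sign of $\partial_sQ$ is clear. Locally, the minimum is taken over a compact interval, so $P$ is semiconcave in coordinates. Its distributional Hessian is therefore a measure with nonpositive singular part. By Alexandrov's theorem, $P$ has a second order expansion almost everywhere, whose Hessian is the density of the absolutely continuous part [3, Chapter 6]. At such a point $x$, some $Q(\cdot,s)$ touches $P$ from above, so $LP(x)\le LQ(x,s)\le H(x)$. □

The next lemma produces an elliptic supersolution in which the metrics at earlier times appear as a source term.

**Lemma 3** (elliptic supersolution). *Let $U>0$ solve (2) on $M\times[0,T]$. Let $0\le\tau<T$ and $\varepsilon\ge0$, and let $\mu$ be a probability measure on $[0,\tau]$. Then*
$$P:=\min_{\tau<s\le T}\Big((s-\tau)^{-\eta}\,U(\cdot,s)+\varepsilon\int\!\!\int_t^sU(\cdot,t')\,dt'\,d\mu(t)\Big)$$
*satisfies*
$$LP\le P^p-SP,\qquad\text{where}\quad SP:=\frac{\varepsilon}{\eta+1}\int U^p(\cdot,t)\,d\mu(t). \tag{3}$$

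*Proof.* Let $Q(\cdot,s)$ be the expression being minimised, and write $U=U(\cdot,s)$. By (2),
$$LQ=\frac1\eta(s-\tau)^{-\eta}U^{p-1}\partial_sU+\frac{\varepsilon}{\eta+1}U^p-SP.$$
At a minimising $s$, the inequality $\partial_sQ\le0$ reads
$$(s-\tau)^{-\eta}\partial_sU\le\eta(s-\tau)^{-\eta-1}U-\varepsilon U.$$
Since $\eta p=\eta+1$, we obtain there
$$LQ\le\big((s-\tau)^{-\eta}U\big)^p-\Big(\frac\varepsilon\eta-\frac\varepsilon{\eta+1}\Big)U^p-SP\le P^p-SP.$$
Lemma 2 now applies. □

**Lemma 4** (lower bound from completeness). *Let $(M,\hat g)$ be complete with $\mathrm R_{\hat g}\le-1$ outside a compact set $K\neq\emptyset$. Let $\theta>0$ satisfy $\beta(\hat g)<\kappa\theta/2$. Then there is $\delta_0>0$, depending only on $m$, $\theta$ and $\beta(\hat g)$, with the following property.*

*Suppose that $P>0$ is locally Lipschitz, $S\ge0$ is continuous and $LP\le P^p-SP$. Suppose also that a proper, locally Lipschitz function $d\ge0$ satisfies*
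$$|\nabla d|\le CP^\theta(1+S)^{2/5} \tag{4}$$
*for some constant $C$. Then $P\ge\delta:=\min\{\delta_0,\min_KP\}$ on $M$.*

*Proof.* Rescaling $d$, we may assume $C=1$. Choose $b>\beta(\hat g)$ and $\delta_0,\sigma>0$ such that
$$\kappa(1-\delta_0^{p-1})\ge\frac{2b}\theta+\sigma.$$
Then $\sigma\le\kappa$ and $\int e^{-b\rho^2}<\infty$. The open set $\{P<\delta\}$ does not meet $K$, so on it
$$\Delta P\le-\Big(\frac{2b}\theta+\sigma(1+S)\Big)P.$$
Let $h=-\log P$. Testing with $\Psi/P$ and discarding the term $\int\Psi|\nabla h|^2$ gives
$$\int\Big(\frac{2b}\theta+\sigma(1+S)\Big)\Psi\le-\int\langle\nabla h,\nabla\Psi\rangle \tag{5}$$
for every test function $\Psi$ which vanishes on $\{P\ge\delta\}$.

Fix $0<\varepsilon\le1$ with $5b\varepsilon\le\theta\sigma$. For $N>0$ define
$$y=(N-\varepsilon d)_+P^{-\theta},\qquad z=b\big(y^2-\rho^2-N^2\delta^{-2\theta}\big),\qquad \Psi=\Phi(z)\,e^{-b\rho^2},$$
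where $\Phi(z)=(e^{z/5}-1)_+^5$. Note that $\Phi'=\Phi+\Phi^{4/5}$.

On $\{z>0\}$ we have $P<\delta$, $\rho<y$ and $d<N/\varepsilon$. Since $d$ is proper, $\Psi$ is admissible in (5). On this set,
$$\nabla y=\theta y\nabla h-\varepsilon P^{-\theta}\nabla d,\qquad \nabla\Psi=2be^{-b\rho^2}\big(\Phi'\,y\nabla y-(\Phi'+\Phi)\rho\nabla\rho\big).$$
Using (4), $\Phi\le\Phi'$ and $\rho<y$, we find
$$\begin{aligned}-\langle\nabla h,\nabla\Psi\rangle&\le2be^{-b\rho^2}\Phi'\Big(-\theta y^2|\nabla h|^2+y|\nabla h|\big(2+\varepsilon(1+S)^{2/5}\big)\Big)\\&\le\frac b{2\theta}e^{-b\rho^2}\Phi'\,\big(2+\varepsilon(1+S)^{2/5}\big)^2\\&\le\frac b{2\theta}e^{-b\rho^2}\big(\Phi+\Phi^{4/5}\big)\big(4+5\varepsilon(1+S)^{4/5}\big)\\&\le\frac b{2\theta}e^{-b\rho^2}\big(4\Phi+5\varepsilon X+9X^{4/5}\big),\end{aligned}$$
where $X=(1+S)\Phi(z)$. When this is inserted in (5), the term with $4\Phi$ cancels and the term with $5\varepsilon X$ is absorbed. What remains is
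$$\int Xe^{-b\rho^2}\le\frac{9b}{\theta\sigma}\int X^{4/5}e^{-b\rho^2}.$$
By Hölder's inequality,
$$\int\Phi(z)e^{-b\rho^2}\le\int Xe^{-b\rho^2}\le\Big(\frac{9b}{\theta\sigma}\Big)^5\int e^{-b\rho^2}.$$
The right side is finite and independent of $N$. As $N\to\infty$, we have $z\to\infty$ at every point of $\{P<\delta\}$. By Fatou's lemma this open set has measure zero, so it is empty. □

The following estimate is a weighted variant of the a priori bounds of Pigola, Rigoli and Setti [13].

**Lemma 5** (a priori bound). *Let $(M,\hat g)$ be complete with $\beta=\beta(\hat g)<\infty$, and let $A>0$. Let $P\ge\delta>0$ and $\psi$ be locally Lipschitz with*
$$\operatorname{div}(P^2\nabla\psi)\ge AP^{p+1}\psi^p\quad\text{in }\{\psi>0\}.$$
*Then $\psi\le(4\eta^2/A)^\eta e^{4\beta}/\delta$.*

*Proof.* For large $r$, let $N=r^2$, $n=2N\eta+2$ and $\chi=\min\{1,(2-\rho/r)_+\}$. Testing with $\psi_+^{N-1}\chi^n$ and applying Young's inequality gives
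$$A\int P^{p+1}\psi_+^{N+p-1}\chi^n\le\frac{n^2}{4(N-1)r^2}\int P^2\psi_+^N\chi^{n-2}.$$
The coefficient on the right tends to $\eta^2$, so it is eventually at most $C_0:=2\eta^2$. With $Y=\psi_+^{p-1}\chi^2$, this means
$$\int_{B_{2r}}\big(AP^{p-1}Y-C_0\big)P^2Y^{N\eta}\le0.$$
Where the bracket is negative, we have $Y^\eta\le(C_0/A)^\eta/P$. Hence the integrand is everywhere at least $-C_0(C_0/A)^{N\eta}\delta^{2-N}$.

Suppose that $\psi>\gamma\ge(2C_0/A)^\eta/\delta$ on a bounded open set $O\neq\emptyset$. For large $r$, the integrand is at least $C_0\delta^2\gamma^N$ on $O$. Therefore
$$\gamma^N\operatorname{Vol}(O)\le(C_0/A)^{N\eta}\delta^{-N}\operatorname{Vol}(B_{2r}).$$
Taking $N$-th roots and letting $r\to\infty$ yields $\gamma\le(C_0/A)^\eta e^{4\beta}/\delta$. The claim follows. □

**Lemma 6** (uniqueness above a barrier). *Let $(M,\hat g)$ be complete with $\beta(\hat g)<\infty$. Let $0<U\le\overline U$ be solutions of (2) on $M\times[0,T[$ with the same initial value. If $U\ge\delta t^\eta$ on $M\times[0,T']$ for some $\delta>0$ and $T'<T$, then $U=\overline U$ on $M\times[0,T']$.*

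*Proof.* Let $P=\min_{0<s\le T'}s^{-\eta}U(\cdot,s)$. Then $P\ge\delta$, and $LP\le P^p$ by Lemma 3.

For $T'/T<\lambda<1$, the function $\tilde U(\cdot,t)=\lambda^\eta\,\overline U(\cdot,t/\lambda)$ solves (2) on $M\times[0,T']$ with $\tilde U(\cdot,0)<U_0$. Define
$$Z(\cdot,s)=(\eta+1)s^{-\eta-1}\int_0^s(\tilde U-U)\,dt,\qquad\zeta=\max_{0<s\le T'}Z(\cdot,s).$$
Note that $Z\to-\infty$ locally uniformly as $s\searrow0$. Suppose $Z(x,s)=\zeta(x)>0$. Then $\partial_sZ\ge0$ gives $\tilde U-U\ge s^\eta\zeta$ at $(x,s)$. By (2), the ordering of the initial values and convexity,
$$LZ\ge s^{-\eta-1}(\tilde U^p-U^p)\ge(s^{-\eta}U+\zeta)^p-(s^{-\eta}U)^p\ge(P+\zeta)^p-P^p$$
at that point. Lemma 2, applied to $-Z$, shows that $L\zeta\ge(P+\zeta)^p-P^p$ in $\{\zeta>0\}$. On this set, $\phi=\zeta/P$ satisfies
$$\operatorname{div}(P^2\nabla\phi)=\kappa(PL\zeta-\zeta LP)\ge\kappa P^{p+1}\big((1+\phi)^p-1-\phi\big)\ge cP^{p+1}\phi^p$$
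with $c=c(m)>0$. By Lemma 5, $\phi^*:=\sup\phi$ is finite.

Suppose $\phi^*>0$, and let $0<\gamma<\phi^*$. The function $\psi=(\phi-\gamma)/(\phi^*-\gamma)$ has supremum $1$. It satisfies the hypothesis of Lemma 5 with $A=c\gamma^p/(\phi^*-\gamma)$. Since $A\to\infty$ as $\gamma\nearrow\phi^*$, this contradicts Lemma 5.

Hence $\zeta\le0$. Letting $\lambda\nearrow1$ gives $\int_0^{T'}(\overline U-U)\,dt\le0$, and so $\overline U=U$. □

*Proof of Theorem 2.* Exhaust $M$ by smooth, connected domains $\Omega_1\Subset\Omega_2\Subset\cdots$. By Lemma 1 (i) and a finite covering, there are constants $C_k\ge\max\{k^\eta,\max_{\overline\Omega_k}U_0\}$ such that every positive solution $\tilde U$ of (2) on $M\times[0,\tilde T[$ with $\tilde U(\cdot,0)\le U_0$ satisfies $\tilde U\le C_k$ on $\overline\Omega_k$ for $t\le k$.

For $k\geq2$, let $U_k$ solve (2) on $\Omega_k\times[0,k]$ with boundary value $C_k$. As its initial value we take a smooth function which is at least $U_0$, equals $U_0$ in $\Omega_{k-1}$, and equals $C_k$ near $\partial\Omega_k$. This problem has the supersolution $(A+Ct)^\eta$ for large $A$ and $C$. It also has the positive subsolution $\varepsilon\varphi$ for small $\varepsilon$, where $\Delta\varphi=\Lambda\varphi$ with $\Lambda$ large and $\varphi=1$ on $\partial\Omega_k$. Between these barriers the equation is uniformly parabolic, so a solution exists by [10, Chapter V]. By comparison,
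$$U_k\ge\tilde U\quad\text{for every $\tilde U$ as above, wherever both are defined.} \tag{6}$$

Let $T$ be the supremum of all $T'$ such that $\liminf_k\min_{K\times[0,T']}U_k>0$ for every compact set $K$. We claim that $T>0$.

By Lemma 1 (i), every point has a neighbourhood and an initial time interval on which the $U_k$ have a uniform positive lower bound for large $k$. In particular, there are a small ball $B$ and constants $t_0>0$ and $0<c\le1$ with $U_k\ge(ct)^\eta$ on $\overline B\times[0,t_0]$ for large $k$. For each $\Omega$ as in Lemma 1 (ii), comparison gives
$$U_k\ge(ct)^\eta\varphi_\Omega\quad\text{on }(\Omega\setminus\overline B)\times[0,t_0]$$
for large $k$. Together with the local bounds near $t=0$, this shows $T\ge t_0$.

Lemma 1 (i) also gives local upper bounds. Thus De Giorgi–Nash–Moser and Schauder estimates apply up to $t=0$, as in the proof of [15, Theorem 1]. A subsequence converges locally smoothly to a positive solution $U$ on $M\times[0,T[$ with initial value $U_0$. By (6) and the definition of $T$, this flow is maximally stretched. In particular, it does not depend on the background metric.

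(1) Take $\hat g$ as background. Then $L1\ge1$, so $t^\eta$ is a subsolution and $U_k\ge t^\eta$. Hence $T=\infty$ and $g(t)\ge t\hat g$.

(2) Suppose $\hat g$ is complete with $\mathrm R_{\hat g}\le-1$ outside a compact set, which we may take to lie in $\Omega_1$. Given $T'<T$, choose $0<c\le1$ with $U_k\ge(ct)^\eta$ on $\overline\Omega_1\times[0,T']$ for large $k$. Comparison on $\Omega_k\setminus\overline\Omega_1$ yields
$$g(t)\ge ct\,\hat g\quad\text{for }t\le T'. \tag{7}$$
So the flow is instantaneously complete.

For the converse, fix any background metric and a small ball $B\Subset\Omega_1$. Let $B^k\Subset\Omega_1$ be concentric balls whose radii decrease strictly to that of $B$, and let $D_k=\Omega_k\setminus\overline{B^k}$. By the solution of the Loewner–Nirenberg problem on compact manifolds with boundary [11, 1], there is $V_k>0$ with $LV_k=V_k^p$ in $D_k$ and $V_k\to\infty$ at $\partial D_k$.

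If $\varphi\geq0$ and $L\varphi\ge\varphi^p$, then $\varphi/V_k$ has no interior maximum $\lambda>1$. Indeed, at such a point we would have $0\le L(\lambda V_k-\varphi)\le(\lambda-\lambda^p)V_k^p<0$. Consequently $V_{k+1}\le V_k$, and $V_k\ge\varphi_{\Omega_l}$ on $D_k\cap\Omega_l$ for $k\geq l$. So $V_k$ decreases to a smooth solution $V>0$ of $LV=V^p$ on $M\setminus\overline B$, and $V$ is bounded away from zero near $\partial B$.

Choose a smooth $U_0>0$ on $M$ with $U_0\le V$ on $M\setminus\overline B$ and $U_0=V$ outside a compact set. Any flow starting from $U_0$ satisfies $U\le(1+t)^\eta V_k$ on $D_k$ for all $k$. Hence $g(t)\le(1+t)g_0$ outside a compact set. If $g(t)$ is complete for some $t$, then $g_0$ is complete, and $\mathrm R_{g_0}=-1$ outside a compact set. □

*Proof of Theorem 3.* Let $U$ be the given flow, restricted to a compact time interval $[0,T']$. Let $K\neq\emptyset$ be compact with $\mathrm R_{\hat g}\le-1$ outside $K$. Let $P$ and $S$ be given by Lemma 3 on this interval, with $\varepsilon>0$. We verify (4), with constants $C$ that may depend on $\varepsilon$ and $\tau$.

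In case (2), take $\tau=0$ and let $d$ be the $g_0$-distance from a point. This function is proper because $g_0$ is complete. By (3),
$$|\nabla d|\le U_0^{\frac1{2\eta}}=C(SP)^\theta,\qquad\theta=\frac2{m+2}\le\frac25.$$
So (4) holds, and $\kappa\theta/2=\frac{m-2}{4(m-1)(m+2)}$.

In case (1), take $0<\tau<T'$ and let $\mu$ be the uniform measure on $[0,\tau]$. With $I=[\frac\tau2,\tau]$, the definitions of $P$ and $S$ give
$$\int_IU\,dt\le CP,\qquad\int_IU^p\,dt\le CSP.$$
Let $d(x)=\int_I\operatorname{dist}_{g(t)}(x_0,x)\,dt$. Since $g(t)$ is complete for every $t\in I$, Fatou's lemma shows that $d$ is proper. Moreover, $|\nabla d|\le\int_IU^{\frac2{m-2}}\,dt$.

If $m\ge4$, Jensen's inequality gives (4) with $\theta=\frac2{m-2}$, for which $\kappa\theta/2=\frac1{4(m-1)}$. If $m=3$, then $p=5$ and
$$\int_IU^2\,dt\le\Big(\int_IU\,dt\Big)^{3/4}\Big(\int_IU^5\,dt\Big)^{1/4}\le CPS^{1/4}.$$
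This gives (4) with $\theta=1$, for which $\kappa\theta/2=\frac1{16}$.

In all cases, Lemma 4 yields
$$P\ge\delta:=\min\Big\{\delta_0,\ (T')^{-\eta}\min_{K\times[0,T']}U\Big\}.$$
This bound is independent of $\varepsilon$ and $\tau$. We let $\varepsilon\searrow0$, and in case (1) also $\tau\searrow0$, to obtain $U\ge\delta t^\eta$ on $M\times[0,T']$. By Lemma 6, $U$ agrees on $[0,T']$ with the maximally stretched flow. Since $T'$ was arbitrary, the proof is complete. □

*Proof of Theorem 1.* The metric $\hat g=m(m-1)g_{\mathbb H}$ is complete with $\mathrm R_{\hat g}=-1$ and $\beta(\hat g)=0$. Apply Theorem 2 (1) and Theorem 3. □

*Proof of Theorem 4.* It suffices to construct $\hat g$ together with a complete, scalar flat conformal metric $g_0$ such that $\hat g/g_0$ is unbounded. Then the constant flow $g_0$ and the maximally stretched flow are both complete, and they differ by (7).

*The case $m\ge4$.* Let $n=m-2$ and $h(s)=\ell/\cosh s$ with $\ell>0$. On $\mathbb R\times\mathbb S^n\times\mathbb S^1$ consider
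$$g_0=ds^2+h^2g_{\mathbb S^n}+h^{-n}w^2d\vartheta^2,$$
which is complete for any smooth $w(s)>0$. By the warped product formula, $\mathrm R_{g_0}=2(q-w''/w)$, where
$$q=\frac{n(n-1)(1-h'^2)}{2h^2}-\frac{nh''}h+\frac{(h^{n/2})''}{h^{n/2}}=a^2\cosh^2s+O(1),\qquad a=\frac1\ell\sqrt{\frac{n(n-1)}2}.$$
The $O(1)$ term does not depend on $\ell$, so $q>0$ if $\ell$ is small. The solution of $w''=qw$ with $w(0)=1$ and $w'(0)=0$ is then even and positive, and it makes $g_0$ scalar flat.

For $s\ge0$, the function $\omega=w'/(aw\cosh s)\ge0$ satisfies
$$\omega'=a\cosh s\,\big(1-\omega^2+o(1)\big)-\omega\tanh s.$$
Hence $\omega\to1$ as $s\to\infty$. For the volume density $J=h^{n/2}w$, both $\Delta_{g_0}s=J'/J$ and $\log J$ therefore equal $(1+o(1))\,a\cosh s$.

Let $\hat g=c\cosh(s)\,g_0$ with $0<c<(m-1)a$. Then
$$\mathrm R_{\hat g}=-\frac{\Delta_{g_0}\cosh^\eta s}{\kappa c\cosh^{\eta+1}s}\ \longrightarrow\ -\frac{(m-1)a}c<-1\qquad\text{as }|s|\to\infty.$$
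The $\hat g$-distance from $\{s=0\}$ is $(2+o(1))\sqrt{c\cosh s}$. The logarithm of the volume enclosed by the corresponding level sets is $(1+o(1))\,a\cosh s$. Thus $\beta(\hat g)=\frac a{4c}$, which tends to $\frac1{4(m-1)}$ as $c\nearrow(m-1)a$.

*The case $m=3$.* Our example lies between the capacity criteria of Labutin [9] and Karakhanyan [8] for complete metrics of negative and of zero scalar curvature. We verify its properties directly.

Let $\ell_k=k4^{-k}$ for $k\ge2$, so that $\frac14<\ell_{k+1}/\ell_k\le\frac38$. Start with a segment of length $\ell_2$ in $\mathbb R^3$, and repeatedly replace each segment of length $\ell_k$ by its two end segments of length $\ell_{k+1}$. Let $E$ be the resulting Cantor set and $\nu$ its natural probability measure. A ball of radius $\ell_j$ centred on $E$ has $\nu$-measure comparable to $2^{-j}$. Define
$$U_0(x)=\int\frac{d\nu(y)}{|x-y|},\qquad V(x)=\int\frac{f(|x-y|)}{|x-y|}\,d\nu(y),\qquad f(r)=\Big(\log\frac1r\Big)^{1/4},$$
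where $V$ is considered only for $0<\operatorname{dist}(x,E)\le\ell_2$. There $r=|x-y|\le\frac14$, and the Euclidean Laplacian satisfies
$$\Delta\big(f(r)/r\big)=f''(r)/r\asymp r^{-3}\big(\log\tfrac1r\big)^{-3/4}.$$
We sum over the scales $\ell_j$ with $j\le k$. On $A_k=\{\ell_{k+1}<\operatorname{dist}(\cdot,E)\le\ell_k\}$ this gives, uniformly in $k$,
$$U_0\asymp2^kk^{-1},\qquad V\asymp2^kk^{-3/4},\qquad\Delta V\asymp2^{5k}k^{-15/4}\asymp V^5.$$

The metric $g_0=U_0^4g_{\mathbb R^3}$ is scalar flat. By the Kelvin transform, it extends smoothly to $M=\mathbb S^3\setminus E$. Let $\hat g$ be a conformal metric on $M$ which equals $cV^4g_{\mathbb R^3}$ near $E$. For small $c>0$ we have $\mathrm R_{\hat g}=-8c^{-1}V^{-5}\Delta V\le-1$ near $E$.

A curve crossing $A_k$ has Euclidean length at least $\frac58\ell_k$. Its $g_0$-length is therefore at least a constant times $k^{-1}$, and its $\hat g$-length at least a constant times $k^{-1/2}$. So both metrics are complete, and the $\hat g$-distance from a fixed point to $A_k$ grows at least like $\sqrt k$. The Euclidean volume of $A_k$ is at most $C2^k\ell_k^3$, so $\operatorname{Vol}_{\hat g}(A_k)\le C2^k$. Hence $\beta(\hat g)<\infty$. Finally, $\hat g/g_0\asymp k$ on $A_k$ is unbounded. □
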